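# Helium photo-ionization in the limit of high double excitation: the Ericson fluctuations die out

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fluctuations of the total photo-ionization cross-section of the three-dimensional helium atom vanish as the energy $E$ approaches the double ionization threshold $E=0$ from below. At a resolution equal to the Rydberg spacing $|E|^{3/2}$, the cross-section is a linear background plus $O(|E|^{\mu-\epsilon})$, where $\mu=1.0558\ldots$ is Wannier's exponent. The mean absolute fluctuation obeys the same bound at every finer power-law resolution. At coarser power-law resolutions the fluctuations are smaller than any power of $|E|$. The proof applies to the exact non-relativistic Hamiltonian with a fixed nucleus.

&nbsp;

Just below its double ionization threshold, helium has a dense spectrum of overlapping resonances and a mostly chaotic classical limit [1]. Grémaud and Delande computed its photo-ionization cross-section up to the $N=9$ threshold of He$^+$ and found that the regime of Ericson fluctuations was close [2,3]. Later calculations reached $N\approx17$ [4]. Byun, Choi, Lee and Tanner predicted from closed-orbit theory that the fluctuations decay as $|E|^{1.306}$, and this was confirmed numerically in collinear [5] and planar [6] models. The onset of the Ericson regime has been derived for random matrices [7], while the rigorous threshold analysis of [8] concerns two-cluster thresholds. We know of no proof for the real atom that the fluctuations decay, or even that the cross-section resolved at the Rydberg spacing has a limit.

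In this letter we prove both statements, with a power law valid for all large $N$. The result also covers resolutions much finer than the inverse classical period, which no finite sum over closed orbits describes. Our exponent is an upper bound and falls $1/4$ short of the one predicted in [5]. The idea is to separate the wave emitted by the atom into a fast part, in which one electron leaves for good, and a slow part. Only the slow part can return to the nucleus. It must first travel along Wannier's saddle [9], and the uncertainty principle limits how much of it can do so.

In atomic units the Hamiltonian is
$$H=\frac{\mathbf p_1^2+\mathbf p_2^2}{2}-\frac Z{r_1}-\frac Z{r_2}+\frac1{r_{12}}.\tag1$$
Let $E_g$ be the ground-state energy and $f$ the dipole operator applied to the ground state. We use only that $f$ is real and square integrable against every polynomial weight [10]. With $F(z)=\langle f|(H-z)^{-1}|f\rangle$, the cross-section at Lorentzian half-width $\Gamma$ is
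$$\sigma_\Gamma(E)=4\pi\alpha_{\rm fs}(E-E_g)\,{\rm Im}\,F(E+i\Gamma).$$
We take $1\le Z<9/4$, which includes He and H$^-$. Wannier's exponent
$$\mu=\frac14\sqrt{\frac{100Z-9}{4Z-1}}-\frac14$$
then lies between $1$ and $3/2$.

**Theorem.** *There are complex numbers $a_k$ and real numbers $\sigma_0,\sigma_1$ with the following properties.*

*(i) For every $\beta<3/2$ and every $n$, $F(z)=\sum_{k<n}a_kz^k+O(|z|^n)$ as $z\to0$ with ${\rm Im}\,z\ge|z|^\beta$.*

*(ii) For every $\epsilon>0$, all small $E<0$ and all $0<\Gamma\le|E|^{3/2}$,*
$$|\sigma_\Gamma(E)-\sigma_0-\sigma_1E|\le C_\epsilon\,|E|^{\mu-\epsilon}\,\frac{|E|^{3/2}}{\Gamma}.\tag2$$

*(iii) For every $\epsilon>0$ and $K>3/2$, all small $E<0$ and all $|E|^K\le\Gamma\le|E|^{3/2}$,*
$$\frac1{|E|}\int_{2E}^{E}|\sigma_\Gamma(E')-\sigma_0-\sigma_1E'|\,dE'\le C_{\epsilon,K}\,|E|^{\mu-\epsilon}.\tag3$$

Throughout, $\nu$ is a large parameter and $z=E+i\Gamma$ satisfies $|z|\le2\nu^{-2}$ and $\Gamma\ge\nu^{-2K}$, with $K\ge3$ fixed but arbitrary. We fix a small $\delta>0$ and set
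$$\gamma=\nu^{-3+\delta},\qquad R_\gamma=\gamma^{-2/3},\qquad R_*=\nu^{2-\delta/3},$$
so that $R_\gamma\ll R_*\ll\nu^2$. *Negligible* means $O(\nu^{-n})$ for every $n$. The constants $c,C$ and those in $\lesssim$ do not depend on $\nu$ or $z$. Fixed multiples of $\epsilon$ are renamed $\epsilon$ when convenient.

We use the hyperradius $R=(r_1^2+r_2^2)^{1/2}$, the direction $\Omega\in S^5$, and McGehee's momenta $v=\sqrt R\,p_R$ and $\eta=\sqrt R\,p_\perp$ [11]. The potential is $U(\Omega)/R$, so classically
$$RH=\tfrac12(v^2+|\eta|^2)+U.$$

At a critical point of $U$ the force is proportional to $(\mathbf r_1,\mathbf r_2)$, which makes the configuration collinear. If the electrons are on the same side with $r_1>r_2$, this requires $Z/r_1^3-1/(r_1r_{12}^2)=Z/r_2^3+1/(r_2r_{12}^2)$, which is impossible. If they are on opposite sides, the function $Z/r^3-1/(rr_{12}^2)$, which decreases for $r<r_{12}$, must take equal values at $r_1$ and $r_2$. The critical set is therefore the Wannier sphere $W=\{\mathbf r_1=-\mathbf r_2\}$. With $x=\arctan(r_2/r_1)-\pi/4$ and the bending angle $\varphi=(\pi-\theta_{12})/2$,
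$$U=-\frac{v_0^2}2-\frac{12Z-1}{2\sqrt2}x^2+\frac{\varphi^2}{2\sqrt2}+\dots,\qquad v_0^2=\sqrt2\,(4Z-1).\tag4$$

We first need an observable that increases along the motion. We combine McGehee's function $v$ with a convex function of the type used by Graf and Yafaev [12]. Fix a smooth decreasing $\theta(R)>0$, a function of $R/R_*$ only, such that
$$\theta=1\ \text{for }R\le R_*,\qquad \theta\lesssim(R_*/R)^2,\qquad |(R\partial_R)^k\theta|\le C_k\theta,$$
and with $|R\theta'|+|R^2\theta''|$ small. Our choice of scales gives
$$\theta R|z|\lesssim R^{-\delta/6}\quad(R\ge1),\qquad R^{-3/2}\lesssim\gamma R^{-\delta/6}\quad(R\ge R_*/2).\tag5$$
Put $\Delta=|\eta|^2+{\rm dist}(\Omega,W)^2$ and
$$\mathfrak n=R^{-1/2}\Big[\theta\Big(p^2+\frac1{r_1}+\frac1{r_2}\Big)+\frac{r_1^2p_1^2+r_2^2p_2^2}{R^2}+\frac1{r_{12}}\Big].$$
For classical observables, $q\succeq q'$ means $q-q'\ge\lambda H$ for some smooth $\lambda(\mathbf r_1,\mathbf r_2)$ with $|\partial^k\lambda|\lesssim\theta R^{-1/2-|k|}$.

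**Lemma 1.** *There are a smooth positive function $\rho(\mathbf r_1,\mathbf r_2)$ and a constant $b_*>0$ with the following properties. The field $\nabla\rho$ is tangent to the three collision planes. For $R\ge1$, $\rho\asymp R^{3/2}$, $\partial_R\rho\gtrsim R^{1/2}$ and $|\partial^k\rho|\lesssim R^{3/2-|k|}$. The time derivatives $b=\dot\rho$ and $q=\dot b$ satisfy, for both signs,*
$$q\succeq c\,\mathfrak n-C/\rho\qquad(R\ge1),\tag6$$
$$q\succeq \frac c\rho\big[\Delta\pm(b^2-b_*^2)\big]\qquad(1\le R\le R_*).\tag7$$

*Proof.* Choose a smooth rotation-invariant $k_1$ on $S^5$ that vanishes near $W$, equals $-r_j^2/R^2$ near $r_j=0$, and equals $r_{12}^2/R^2$ near $r_{12}=0$. For $M$ large, $-\nabla k_1\cdot\nabla U\gtrsim|U|$ wherever $|U|\ge M-1$. Let $\Psi$ be smooth, zero below $-M$, constant above $M$, and with $\Psi'>0$ in between. Set $k=-\Psi(U)+\tau_1k_1$ with $\tau_1$ small. Then $D=-\nabla k\cdot\nabla U$ is comparable to ${\rm dist}(\Omega,W)^2$ near $W$, and to $R/r_1+R/r_2+R/r_{12}$ elsewhere. Moreover $(1+|U|)|\nabla k|^2\lesssim D$.

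For $\rho_1=\frac23R^{3/2}\kappa$ with $\kappa=1+\tau k$, direct computation gives $b_1=\kappa v+\frac23\nabla\kappa\cdot\eta$ and
$$R^{3/2}q_1-\kappa RH=\frac\kappa2|\eta|^2+\frac{2\tau}3\big(\eta\cdot\nabla^2k\,\eta+v\nabla k\cdot\eta+D\big).$$
For small $\tau$ the right side exceeds $\frac13|\eta|^2+\frac23\tau D-C\tau^2v^2|\nabla k|^2$. Modulo $H$ we have $v^2=-|\eta|^2-2U$, so the last term is absorbed and $q_1\succeq cR^{-3/2}(|\eta|^2+D)$.

Put $b_*=v_0\,\kappa|_W$. The same substitution bounds $\pm(b_1^2-b_*^2)$ by $C(|\eta|^2+D)$ and $Rp^2$ by $C(1+D)$. This proves (6) and (7) for $\rho_1$, with $\theta=1$.

Next take $\rho_0=\frac23m^{3/2}$ with $m=(r_1^4+r_2^4)^{1/4}$, so that $\nabla_j\rho_0=m^{-5/2}r_j^2\mathbf r_j$. By Cauchy–Schwarz,
$$p\cdot\nabla^2\rho_0\,p\ge\tfrac12m^{-5/2}(r_1^2p_1^2+r_2^2p_2^2).$$
The nuclear attraction contributes $-Zm^{-5/2}(r_1+r_2)$ to $q_0$. The repulsion contributes at least $\frac12m^{-5/2}R^2/r_{12}$, because
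$$(\mathbf r_1-\mathbf r_2)\cdot(r_1^2\mathbf r_1-r_2^2\mathbf r_2)\ge\tfrac12R^2r_{12}^2.$$
So $\rho_0$ satisfies (6) with $\theta=0$.

Finally set $\rho=\theta\rho_1+(1-\theta)\rho_0$. The difference $\rho_1-\rho_0$ vanishes to second order on $r_1=0$ and on $r_2=0$. The terms of $q$ containing derivatives of $\theta$ are therefore at most $C(|R\theta'|+|R^2\theta''|)\mathfrak n$, and are absorbed. Inside $R\le1$ we interpolate radially to $c_0+c_1R^4$ near the origin, keeping $\partial_R\rho>0$. ∎

Tangency gives $|\nabla_j\rho|\lesssim r_j/\sqrt R$, hence $\mathfrak n\gtrsim(1+b^2)/\rho$. We can thus fix $b_1^*>b_*$ such that
$$q\succeq c\,\mathfrak n+c\,\big(b^2-(b_1^*)^2\big)/\rho\qquad(R\ge1).\tag8$$

We now quantize these inequalities by the commutator method of [13]. The operator $B=i[H,\rho]=\frac12(\nabla\rho\cdot p+p\cdot\nabla\rho)$ generates the flow of $\nabla\rho$. Along this flow $R$ changes by a factor at most polynomial in $t$. Since $|\nabla^2\rho|\lesssim\partial_R\rho/R$, the differential of the flow is also polynomially bounded. So $e^{itB}$ is polynomially bounded on all weighted $L^2$ and $H^1$ spaces.

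If $g'\in C_c^\infty$, the Fourier representation of $g(B)$ and Taylor's formula then expand any commutator with $g(B)$, to any order, in terms of $g^{(k)}(B)$ and iterated commutators with $B$. Each commutator gains a factor $R^{-1/2}$. The Coulomb singularities do not spoil this, because $\nabla\rho$ is tangent to the collision planes: differentiation along it preserves the size of $1/r_1$, $1/r_2$ and $1/r_{12}$, and commutation with it preserves the module of vector fields $\mathbf r_j\otimes\nabla_j$. In particular, $i[H,B]$ and its iterated commutators are dominated by the quadratic form $\mathfrak n[\cdot]$ associated with $\mathfrak n$, with these gains. Inequalities (6)–(8) are quadratic in $p$, so they hold as forms up to potentials of order $R^{-5/2}$.

A *cutoff below $a$* is a smooth function supported in $(-\infty,a)$ and constant near $-\infty$. Let $g$ be a decreasing cutoff with $\sqrt g$ and $g_1=\sqrt{-g'}$ smooth. Let $(H-z)u=j$ and $\psi=\rho^nu$. We have
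$$\rho^nH\rho^{-n}=H+in\rho^{-1/2}B\rho^{-1/2}-\frac{n^2|\nabla\rho|^2}{2\rho^2}.$$
Pairing the equation with $g(B)\psi$ and taking imaginary parts gives
$$2\Gamma\langle g(B)\rangle_\psi+\langle i[H,B]\rangle_{g_1(B)\psi}-2n\langle Bg(B)\rangle_{\rho^{-1/2}\psi}=-2\,{\rm Im}\langle g(B)\psi|\rho^nj\rangle+\text{corrections}.\tag9$$

The corrections are of two kinds. The first is a remainder $O(\|\rho^{-n'}u\|_{H^1}^2)$ with $n'$ arbitrary, which includes everything from $R\le1$. The second consists of terms carrying an extra factor $R^{-\delta/6}$ or smaller. These are bounded by
$$\|(\Gamma+1/\rho)^{1/2}\tilde g(B)\rho^nu\|^2+\mathfrak n[\chi(B)\rho^nu]\tag{10}$$
with $n$ lowered by $\delta/18$. Here $\tilde g$ is a cutoff and $\chi\in C_c^\infty$, supported arbitrarily close to the supports of $g$ and $g'$ respectively.

The term $\lambda H$ hidden in $\succeq$ is harmless. Commuting $H$ through $g_1(B)\rho^n$ produces corrections, a source term, and $\lambda z$, which is a correction by (5).

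We say that a family $u$ with finite weighted norms is *outgoing above $a$* if there is one $M$ such that $\|u\|$ and $\|\rho^ng(B)u\|$ are $O(\nu^M)$ for all $n$ and all cutoffs $g$ below $a$. Then $g(B)u$ is negligible in $R\ge\nu^\alpha$ for every $\alpha>0$. The source $f$ is outgoing above every $a$.

**Lemma 2.** *(a) $(H-z)^{-1}$ preserves the property of being outgoing above $-b_1^*$. (b) If $\Gamma\ge\gamma$, it also preserves the property of being outgoing above $b_*$.*

*Proof.* We bound (10) by a fixed power of $\nu$, by induction on $n$. For $n=0$ this follows from $\Gamma\ge\nu^{-2K}$. For $n>0$ it suffices to show that the left side of (9) dominates (10) with $\tilde g=\sqrt g$ and $\chi=g_1$. The source is then absorbed by Cauchy–Schwarz, and the corrections are covered by the previous step.

In case (a), the second term of (9) exceeds $c\,\mathfrak n[g_1(B)\psi]$ by (8). The third is positive and comparable to or larger than $\|\rho^{-1/2}\sqrt g(B)\psi\|^2$, since $b<-b_1^*$ on the support of $g$.

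In case (b), take $g$ constant near $-b_*$, and accordingly all $\chi$ supported away from $-b_*$. On each part of the support of $g_1$, one sign in (7) makes $\pm(b^2-b_*^2)$ strictly positive. Together with (6), this bounds the second term below by $c\,\mathfrak n[g_1(B)\psi]$, up to a term $C/\rho$ located in $R\ge R_*/2$. That term is a correction, by (5) and $\Gamma\ge\gamma$.

The constant $c$ depends only on the support of $g_1$. We may therefore make $g$ so steep that $cg_1^2\ge C(1+n|b|)g$ for $b\ge-b_*/2$. This absorbs the third term there, and for $b\le-b_*/2$ that term has the right sign. Every admissible $\tilde g$ and $\chi$ is a smooth multiple of such a $\sqrt g$ and $g_1$. ∎

These bounds say nothing about the size of $u$ near the nucleus. As in the one-body problem at zero energy [14], the virial identity supplies it. Call $u$ *tame* if for each $\epsilon>0$ there is $\alpha>0$ with $\|u\|_{L^2(R\le\nu^\alpha)}=O(\nu^\epsilon)$.

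**Lemma 3.** *If $\Gamma\ge\gamma$ and $j$ is tame and outgoing above $b_*$, then so is $u=(H-z)^{-1}j$.*

*Proof.* Let $r=\nu^\alpha$ with $\alpha<1$, and let $I(r)$ and $J(r)$ be the norms of $u$ and $j$ in $R\le r$. The commutator of $H$ with the dilation generator gives $H+p^2/2$. For $\phi$ supported in $R\le2r$, this identity and Poincaré's inequality yield
$$\|\nabla\phi\|^2\lesssim r^2|z|\,\|\nabla\phi\|^2+r\|\nabla\phi\|\,\|(H-z)\phi\|.$$
Since $r^2|z|\to0$, we get $\|\phi\|\lesssim r^2\|(H-z)\phi\|$. Applying this to a truncation of $u$, with the local elliptic estimate, gives $I(r)\lesssim r^2(J(3r)+S)$. Here $S$ is the norm of $u$ in the shell $r/2\le R\le3r$.

Now take a decreasing step $\chi_0(\rho)$ with $-\chi_0'=\chi_1^2$, where $\chi_1$ is supported in $R\asymp r$ and $\chi_1\gtrsim r^{-3/4}$ on that shell. Since $i[H,\chi_0]=-\chi_1B\chi_1$, the equation gives $\langle B\rangle_{\chi_1u}\le2J(Cr)I(Cr)$. By Lemma 2(b), the left side exceeds $\frac12b_*\|\chi_1u\|^2$ up to a negligible term. Therefore, up to negligible terms,
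$$I(r)\lesssim r^2J(Cr)+r^{11/4}\sqrt{J(Cr)I(Cr)}\lesssim\nu^\epsilon r^6J(Cr)+\nu^{-\epsilon}I(Cr).$$
Finitely many iterations remove the last term, because $\|u\|$ is polynomially bounded. Taking $\alpha$ small finishes the proof. ∎

Part (i) of the theorem follows. By Lemma 3 all the vectors $(H-z)^{-k}f$ are tame, and $f$ decays rapidly. Taking $\nu=|z|^{-1/2}$ and $\delta\le3-2\beta$, we get $F^{(k)}(z)=O(|z|^{-\epsilon})$ for every $k$ in the region ${\rm Im}\,z\ge|z|^\beta$. Integrating $F^{(k+1)}$ along the imaginary axis and along circular arcs shows that $F^{(k)}$ has a limit $k!\,a_k$ at $0$. For $\beta>1$ the region is star-shaped about $0$, so Taylor's formula gives (i). It also gives the corresponding expansion of $F'$.

From now on
$$\zeta=-\nu^{-2}+i\gamma,\qquad u=(H-\zeta)^{-1}f.$$
By Lemma 3 and the equation, $\|\rho^{-n'}u\|_{H^1}=O(\nu^\epsilon)$ for $n'$ large enough. Interpolating with Lemma 2(b), all weighted norms of $g(B)u$ are $O(\nu^\epsilon)$ when $g$ is a cutoff below $b_*$.

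The next step measures how much of $u$ stays on the saddle $\Sigma=\{\Omega\in W,\ \eta=0\}$. We use the semiclassical calculus on $S^5$ [15] with $h=R^{-1/2}$. The mechanism is the one found for potentials of order zero [16] and for normally hyperbolic trapping [17].

**Lemma 4.** *For each $\epsilon>0$ there is a phase-space cutoff $\Theta$ on $S^5$, equal to $1$ near $\Sigma$, such that for every fixed $L$*
$$\int_{1\le R\le LR_\gamma}R^{\mu-3/2-\epsilon}\,|\Theta u|^2\,d\mathbf r_1d\mathbf r_2=O(\nu^\epsilon).\tag{11}$$

*Proof.* Put $s=\ln R$ and $u=R^{-9/4}w(s,\Omega)$, so that $|u|^2d\mathbf r_1d\mathbf r_2=R^{3/2}|w|^2ds\,d\Omega$. Statements of negligibility below refer to $\nu^\alpha\le R\le LR_\gamma$, with $\alpha>0$ arbitrary.

*Reduction to first order.* Up to a negligible source,
$$(hD_s)^2w=Pw,\qquad P=-h^2\Lambda^2-2U+2\zeta R-\tfrac{63}{16}h^2,$$
where $D_s=-i\partial_s$ and $-\Lambda^2$ is the Laplacian of $S^5$. Near $\Sigma$ the operator $P$ is elliptic. The equation $A^2-ih\,\partial_sA=P$ can thus be solved to all orders in $h$. The solution is $\sqrt P$, with principal symbol $v_+=(-2U-|\eta|^2+2\zeta R)^{1/2}$, plus a correction with symbol $ih(|\eta|^2+2\zeta R)/4v_+^2+O(h^2)$. Then
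$$(hD_s)^2-P=(hD_s+A)(hD_s-A).$$
By ellipticity $w$ is concentrated on $v=\pm v_+$, and by Lemma 2(b) it is negligible wherever $b<b_*$. This excludes $v=-v_+$. The first factor is therefore invertible on $w$, and near $\Sigma$
$$hD_sw=Aw+\text{negligible}.\tag{12}$$
The imaginary part of $v_+$ is non-negative and $O(h)$. So in a neighbourhood of $\Sigma$ of size $\ell_0$, one unit step in $s$ increases the norm by at most a factor $1+O(\ell_0)+o(1)$.

*The linearized flow.* The rays of (12) obey $\Omega'=\eta/v_+$ and $\eta'=-\nabla U/v_+-\eta/2$, with primes denoting covariant $s$-derivatives. They are stationary on $\Sigma$. By (4), up to relative errors $O(R|\zeta|)$, their linearization is
$$x''+\tfrac12x'=\mu(\mu+\tfrac12)x,\qquad \varphi''+\tfrac12\varphi'+\frac{\varphi}{2(4Z-1)}=0,\qquad\eta_\parallel'=-\tfrac12\eta_\parallel.$$
The second equation holds for both bending components, and $\eta_\parallel$ is the momentum along $W$.

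There is one unstable coordinate $\xi\propto x'+(\mu+\frac12)x$, with rate $\mu$. The other coordinates transverse to $\Sigma$, collected in $y$, contract at the rates $\mu+\frac12$, $\frac14$ and $\frac12$. The rate $\frac14$ uses $Z<9/4$. We choose a rotation-invariant norm in which $|y|$ contracts at rate at least $\frac14$.

By (7), $b'\ge c\Delta$ on the zero-energy shell. Also $b-b_*$ vanishes to second order on $\Sigma$. Integrating along the linear flow shows that its quadratic part is negative definite on $\xi=0$. After rescaling $\xi$, we thus have $b-b_*\le-c|y|^2$ in the cone $|\xi|\le2|y|$ near $\Sigma$.

*Transport.* Set
$$\delta_1=\delta/16,\qquad\delta_2=\epsilon\delta_1,\qquad\ell(s)=e^{-(1/4-\delta_2)s}=h^{1/2-2\delta_2},$$
and take $\ell_0\ll\delta_2$. Cutoffs varying on scales at least $\ell(s)$ belong to the standard class $S_{1/2-2\delta_2}$. For them Egorov's theorem holds over unit steps, and disjoint supports give $O(h^\infty)$ [15].

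We claim that $w(s)$ is negligible in
$$|\xi|\le2|y|,\qquad\ell(s)\le|y|\le C\ell_0.\tag{13}$$
For $|y|\ge\ell_0$ this is Lemma 2(b). One backward step maps the cone strictly into itself and multiplies $|y|$ by more than $e^{1/4-\delta_2/2}$. This exceeds the growth of $\ell$, so the transported cutoffs stay in the class. The region $|y|\ge\ell_0$ is reached at a value of $\ln R$ at least $2\delta_2s$, where Lemma 2(b) still applies. The $O(\ln\nu)$ steps cost only a fixed power of $\nu$, which proves the claim.

Let $\Theta_\ell$ quantize a cutoff with values in $[0,1]$, equal to $1$ on the box $|\xi|,|y|\le\ell$ and supported in the box of size $(1+\epsilon)\ell$. Put $\mathcal M(\ell,s)=\|\Theta_\ell w(s)\|$. For $\ell(s)\le\ell\le\ell_0$,
$$\mathcal M(\ell,s)\le e^\epsilon\mathcal M(\ell',s-1)+\text{negligible},\qquad\ell'=\max\{e^{-\mu+2\epsilon}\ell,\ \ell(s-1)\}.\tag{14}$$
Indeed, the preimage of the support lies in $|\xi|<\ell'$, and its part with $|y|\ge\ell'$ lies in (13).

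*Decay in the smallest box.* Write $\mathcal M(s)=\mathcal M(\ell(s),s)$. Fix $s_1$, and put $T=\delta_1s_1$ and $s_0=s_1-T$. On $[s_0,s_1]$ consider $\tilde w=\Theta_{5\ell(s)}w$. By (14), $\|\tilde w(s)\|\lesssim\mathcal M(s-C)$ up to a negligible term, and likewise for any box of size a fixed multiple of $\ell(s)$.

Use the coordinates $x,\hat{\mathbf r}_1,\hat{\mathbf r}_2$ on $S^5$, and expand $A$ to second order around $\Sigma$. Apart from a scalar phase and a scalar damping, (12) becomes
$$i\partial_s\tilde w=\Big[\frac{h^2D_x^2+U_{xx}x^2}{2hv_0}+\mathcal K(s)\Big]\tilde w+e_1+e_2+\text{negligible}.\tag{15}$$
Here $U_{xx}=-v_0^2\mu(\mu+\frac12)$, and $\mathcal K$ is self-adjoint and acts only on $\hat{\mathbf r}_1,\hat{\mathbf r}_2$.

The term $e_1$ is the error of the expansion. On the box it comes from an operator of size $O\big(h^{-1}(\ell^3+R|\zeta|\ell^2)\big)$, so (5) gives $\|e_1\|\lesssim e^{-\delta s/8}\mathcal M(s-C)$. The term $e_2$ comes from the derivatives of the cutoff. By (13), it is concentrated in $|\xi|\ge5\ell(s)$.

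Under the evolution generated by the bracket in (15), the operator $\hat\xi\propto hD_x/v_0+(\mu+\frac12)x$ is multiplied exactly by $e^{\mu(s_1-s)}$ between $s$ and $s_1$. Apply the spectral projection $\mathbf 1(|\hat\xi|\le3\ell(s_1))$ to Duhamel's formula. The result bounds $\mathcal M(s_1)$, and $e_2$ drops out. The initial term is
$$\|\mathbf 1(|\hat\xi|\le3\ell(s_1)e^{-\mu T})\,\tilde w(s_0)\|.$$

Up to a negligible term, $\tilde w(s_0)$ lies in $|\hat y_x|\le C\ell(s_0)$, where $\hat y_x=hD_x/v_0-\mu x$. The commutator $[\hat\xi,\hat y_x]$ is a non-zero constant times $ih$. Computing a Hilbert–Schmidt norm in the variable $x$ gives the uncertainty inequality
$$\|\mathbf 1(|\hat\xi|\le X)\,\mathbf 1(|\hat y_x|\le Y)\|^2\lesssim XY/h.$$
In our case $XY/h\lesssim e^{-(\mu+1/4-2\epsilon)T}$. The integral of $e_1$ carries a still smaller factor. Hence
$$\mathcal M(s_1)^2\lesssim e^{-(\mu+1/4-2\epsilon)T}\sup_{s_0-C\le s\le s_1}\mathcal M(s)^2+\text{negligible}.$$

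For large $\nu$, the function $\mathcal M(s)^2e^{(\mu+1/4-3\epsilon)s}$ at $s_1$ is thus at most half its supremum over $[s_1/2,s_1]$, plus a negligible term. On the initial range $\nu^{\alpha/2}\le R\le\nu^\alpha$ it is $O(\nu^\epsilon)$ for small $\alpha$, by tameness and (12). Therefore
$$\mathcal M(s)^2\lesssim\nu^\epsilon e^{-(\mu+1/4-3\epsilon)s}.$$

*Return to a fixed box.* Iterate (14) backwards from $\ell=\ell_0$ at $s$. The smallest box is reached at $s'$ with
$$(\mu-2\epsilon)(s-s')=(\tfrac14-\delta_2)s'+O(1),$$
that is, $s'=\mu s/(\mu+\frac14)+O(\epsilon s)$. Consequently $\mathcal M(\ell_0,s)^2\lesssim\nu^\epsilon e^{-(\mu-C\epsilon)s}$ for $R\ge\nu^{2\alpha}$. Tameness covers smaller $R$. Renaming $\epsilon$ and integrating over $s$ gives (11), with $\Theta=\Theta_{\ell_0}$. ∎

Every slow trajectory of the emitted wave leaves from the saddle, so the local estimate controls the whole slow part.

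**Lemma 5.** *For every cutoff $g$ below $b_1^*+2$ and every $\epsilon>0$,*
$$\|g(B)u\|^2\lesssim\nu^\epsilon\,\gamma^{2\mu/3-1-\epsilon}.$$

*Proof.* We show by induction that (10), with $\Gamma=\gamma$, is $O(\nu^\epsilon)$ up to $n=(\mu-\epsilon)/3$. The induction starts at a very negative $n$, where the bound follows from tameness. All terms supported in $b\le\frac34b_*$ are already known to be $O(\nu^\epsilon)$. In (9) we therefore take $g$ constant for $b\le b_*/2$ and positive up to a point beyond $b_1^*+1$.

Let $\Theta'$ be a cutoff equal to $1$ near $\Sigma$ and supported where $\Theta=1$. Gårding's inequality gives $\Delta\ge c(1-\Theta'^*\Theta')-O(h)$. Combining this with (6) and the average of the two inequalities (7),
$$i[H,B]\succeq c\,\mathfrak n-\frac C\rho\Big(\Theta'^*\Theta'\,\mathbf 1_{R\le LR_\gamma}+\mathbf 1_{R\ge LR_\gamma}\Big)\tag{16}$$
up to corrections. The constants are independent of $g$ and $L$.

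Choose $g$ steep enough on $b\ge\frac34b_*$ for $c\,\mathfrak n$ to absorb the third term of (9), as in Lemma 2. Split $g_1^2=g_2^2+g_3^2$, with $g_2$ supported in $b<b_1^*+1$ and $g_3$ in $b>b_1^*$. For $g_3$ use (8), which has no negative term there. For $g_2$ use (16).

Since $g_2^2\le C_g\,g$, the last term of (16) is at most $C_gL^{-3/2}\gamma\langle g(B)\rangle_\psi$. For large $L$ it is absorbed by the first term of (9).

It remains to bound $\Theta'g_2(B)\psi$. Near $W$ the wave has bounded scaled momenta. For $|t|\le h^{-1/2}$, the operator $e^{itB}$ displaces such points of phase space by $O(h^{1/2})$. Hence $g_2(B)$ does not enlarge the region where the wave is concentrated. This term is thus bounded by (11), with $2L$ in place of $L$, plus $O(\nu^\epsilon)$ from $R\le\nu^\alpha$. This closes the induction.

Finally $0<2n<1$, so $(\gamma+1/\rho)\rho^{2n}\ge\gamma^{1-2n}$, and the lemma follows. ∎

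We can now reach the cross-section. Let $z=E+i\Gamma$ with $|E+\nu^{-2}|\le\gamma$ and $\nu^{-2K}\le\Gamma\le\gamma$. Write $G=(H-z)^{-1}$ and $(\phi,\phi')=\int\phi\phi'$, without complex conjugation. The operator $G$ is symmetric for this pairing and $B$ is antisymmetric. Since $f$ is real, the resolvent identity gives
$$F(z)=F(\zeta)+(z-\zeta)F'(\zeta)+(z-\zeta)^2(u,Gu).\tag{17}$$
By (i), the first two terms add up to $a_0+a_1z+O(\nu^{-4})$.

Take a cutoff $g$ below $b_1^*+2$ that equals $1$ on $b\le b_1^*+1$. Let $\chi_\alpha(R)$ be a smooth step rising from $0$ to $1$ between $\nu^\alpha$ and $2\nu^\alpha$. Define the fast and slow parts
$$u_f=\chi_\alpha\,(1-g(B))\,u,\qquad u_s=u-u_f.$$
Lemma 5, with tameness for the inner piece and $\alpha$ small, gives
$$\|u_s\|^2\lesssim\nu^\epsilon\gamma^{2\mu/3-1-\epsilon}.\tag{18}$$

The symmetries of $G$ and $B$ give
$$(u,Gu)=(u_s,Gu_s)+\big((1-g(-B))\,\chi_\alpha\,G(u+u_s),\ u\big).$$
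Both $u$ and $u_f$ are outgoing above $-b_1^*$, and hence so is $u+u_s$. By Lemma 2(a), so is $G(u+u_s)$. As $1-g(-b)$ is a cutoff below $-b_1^*$, the last term is negligible.

Let $\Pi$ be the spectral measure of $H$. The complex measure $d\omega=(u_s,d\Pi\,u_s)$ has total variation at most $\|u_s\|^2$. Equation (17) becomes
$$F(z)=a_0+a_1z+(z-\zeta)^2\int\frac{d\omega(E')}{E'-z}+O(\nu^{-4}).\tag{19}$$
We define $\sigma_0+\sigma_1E$ as the linear part of $4\pi\alpha_{\rm fs}(E-E_g)\,{\rm Im}(a_0+a_1E)$. For $\Gamma\le|E|^{3/2}$, the terms dropped in passing to it are $O(|E|^{3/2})$.

At $E=-\nu^{-2}$, the integral term in (19) is at most a constant times
$$\frac{\gamma^2\|u_s\|^2}{\Gamma}\lesssim\frac{|E|^{3/2+\mu-C(\epsilon+\delta)}}{\Gamma}.$$
Since $\epsilon$ and $\delta$ are arbitrary, this proves (2) for $\Gamma\ge|E|^3$. The quantity $\Gamma\,{\rm Im}\,F(E+i\Gamma)$ is non-negative and increases with $\Gamma$. The case $\Gamma=|E|^3$ therefore implies (2) for all smaller $\Gamma$.

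For (3), note that $u_s$ does not depend on $z$. Moreover, uniformly in $E'$,
$$\int_{|E+\nu^{-2}|\le\gamma}\frac{dE}{|E'-E-i\Gamma|}\lesssim\ln(2+\gamma/\Gamma)\lesssim\ln\nu.$$
The mean modulus of the integral term of (19) over this window is thus at most $C\gamma\|u_s\|^2\ln\nu\lesssim|E|^{\mu-C(\epsilon+\delta)}$. Covering $[2E,E]$ by such windows proves (3), and completes the proof of the theorem.

Near the $N$th threshold of He$^+$ one has $|E|=2/N^2$. At the resolution $\Gamma\sim N^{-3}$, the natural scale of Ericson fluctuations, the deviation from the background is $O(N^{-2.11})$ at every energy. By (2) it still tends to zero uniformly at any resolution $\Gamma=|E|^\beta$ with $\beta<2.555$. This range includes $\Gamma\sim N^{-5}$, the usual phase-space estimate of the mean spacing of resonances at fixed angular momentum, away from the Rydberg accumulation points. There the bound is $O(N^{-0.11})$, and it decays only because $\mu>1$. By (3), narrower resonances cannot raise the mean absolute fluctuation above $O(N^{-2.11})$ at any power-law resolution.

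Our estimate of (19) uses only the norm of the slow wave. The further factor $|E|^{1/4}$ predicted in [5] would require cancellations in the returning wave, which we have not established. We also give no lower bound, no explicit constants, and no statement on partial cross-sections.

In conclusion, the overlap of resonances found by Grémaud and Delande does not lead to a persistent Ericson signal in the total cross-section. For the exact three-dimensional atom the fluctuations fade at least as fast as $|E|^{1.055}$, uniformly at the Rydberg resolution and in the mean at every finer power-law resolution. What remains is a background with a complete asymptotic expansion at the double ionization threshold.

&nbsp;

[1] G. Tanner, K. Richter and J. M. Rost, Rev. Mod. Phys. **72**, 497 (2000).

[2] B. Grémaud and D. Delande, Europhys. Lett. **40**, 363 (1997); arXiv:chao-dyn/9802004.

[3] T. Ericson, Phys. Rev. Lett. **5**, 430 (1960).

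[4] Y. H. Jiang, R. Püttner, D. Delande, M. Martins and G. Kaindl, Phys. Rev. A **78**, 021401 (2008).

[5] C. W. Byun, N. N. Choi, M.-H. Lee and G. Tanner, Phys. Rev. Lett. **98**, 113001 (2007).

[6] M.-H. Lee, C. W. Byun, N. N. Choi and G. Tanner, *Total photoionization cross section of planar helium: scaling laws and collision orbits*, University of Nottingham repository.

[7] S. Köhnes, J. Che, B. Dietz and T. Guhr, arXiv:2603.12068.

[8] E. Skibsted and X. P. Wang, arXiv:2304.11904.

[9] G. H. Wannier, Phys. Rev. **90**, 817 (1953).

[10] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).

[11] R. McGehee, Invent. Math. **27**, 191 (1974).

[12] G. M. Graf, Commun. Math. Phys. **132**, 73 (1990); D. Yafaev, Commun. Math. Phys. **154**, 523 (1993).

[13] C. Gérard, H. Isozaki and E. Skibsted, J. Math. Soc. Japan **48**, 135 (1996).

[14] S. Fournais and E. Skibsted, Math. Z. **248**, 593 (2004).

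[15] M. Zworski, *Semiclassical Analysis* (American Mathematical Society, 2012).

[16] A. Hassell, R. Melrose and A. Vasy, arXiv:math/0502398; I. Herbst and E. Skibsted, arXiv:0710.0594.

[17] S. Nonnenmacher and M. Zworski, arXiv:1302.4483; S. Dyatlov, arXiv:1403.6401.
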